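\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[Large traces and few periodic points]{Differentiable maps with large traces\\ and few periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite $r$ we construct a $C^r$ self-map $f$ of a closed manifold whose Lefschetz numbers $L(f^k)$ grow like $2^k$, although $f$ has at most one periodic orbit of each period and has zero topological entropy. This disproves, in every finite class of differentiability, Shub's conjecture on the growth of periodic points and his entropy conjecture for maps. By Yomdin's theorem the entropy statement cannot be extended to $C^\infty$.

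The zeta function of a horseshoe is an infinite product with one factor for each period. We realize this product by an infinite sequence of continuations that converges in the $C^r$ topology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\parskip 1.5ex

\section{Introduction}

Fixed-point theory rests on the fact that a global trace is a sum of local indices. One purpose of the foundations in \cite{mal} is to pass directly between the two, that is, between traces of parametrized spectra and the index theory of Dold \cite{dold}. For the iterates of a map $f$, the simplest of these traces are the Lefschetz numbers $L(f^k)$. Malkiewich and Ponto refine them to a class in topological restriction homology, which on a manifold of dimension at least three decides whether the points of a given period can be removed by a homotopy \cite{mp}.

These results tell us when periodic points exist. One would also like to know how much dynamics a \emph{large} trace forces. For continuous maps it may force almost none: the map $z\mapsto 2z^2/|z|$ of the Riemann sphere has degree two and only two periodic points. For a $C^1$ self-map $f$ of a closed manifold $M$, two conjectures from 1974 predict otherwise.

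The first is the \textbf{growth conjecture}. Shub and Sullivan proved that if the numbers $L(f^k)$ are unbounded, then $f$ has infinitely many periodic points \cite{ss}. The conjecture \cite{ss,shub74} is that
\begin{equation}\label{eq:growth}
\limsup_{k\to\infty}\tfrac1k\log\#\Fix(f^k)\ \geq\ \limsup_{k\to\infty}\tfrac1k\log|L(f^k)|.
\end{equation}
Shub posed the case $M=S^2$ again in \cite{shub06}. The inequality is clear when all periodic points are nondegenerate, and it has been proved for special classes of maps of spheres, see for instance \cite{ps,gmn}. Graff and Jezierski showed that for any one value of $k$, the number of fixed points of $f^k$ can be made very small by a smooth homotopy, provided $M$ is simply connected of dimension at least three \cite{gj}. This does not bear on \eqref{eq:growth}, which concerns all $k$ at once.

The second is the \textbf{entropy conjecture} \cite{shub74}, which says that the topological entropy $h(f)$ is at least the logarithm of the spectral radius of $f_*$ on $H_*(M;\R)$. It holds for the action on first homology \cite{manning} and on top homology \cite{mipr}, for $C^\infty$ maps \cite{yomdin}, and for diffeomorphisms away from homoclinic tangencies \cite{lvy}.

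We show that both conjectures fail in every finite class of differentiability.

\begin{thm}\label{thm:main}
For every integer $r\geq1$ there are a closed connected smooth $20$-manifold $M$ and a $C^r$ map $f\colon M\to M$ with the following properties.
\begin{itemize}
\item $L(f^k)=1+2^k+2(-1)^k$ for all $k\geq1$. In particular $2$ is an eigenvalue of $f_*$.
\item $f$ has at most one periodic orbit of each minimal period. In particular $\#\Fix(f^k)\leq k^2$.
\item $h(f)=0$.
\end{itemize}
\end{thm}

So the conclusion of the Shub--Sullivan theorem cannot be strengthened to superpolynomial growth, and the smoothness in Yomdin's theorem cannot be lowered to any finite order. Our maps are not invertible. We do not settle \eqref{eq:growth} for $C^\infty$ maps or on $S^2$, and we do not settle either conjecture for diffeomorphisms.

As far as we recall, a non-invertible $C^1$ counterexample to the entropy conjecture was announced by OpenAI in 2026, by a construction that also stores information in auxiliary ``registers.'' We have not been able to consult that text. We claim no priority for the entropy statement when $r=1$, and nothing below depends on it.

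The proof is an Eilenberg swindle. A horseshoe is described by a matrix $M(t)$ of polynomials, in which a term $\pm t^n$ records a branch that takes $n$ units of time. Its zeta function is $\det(1-M)^{-1}$. We remove the terms of degree $n$ from $M$, for $n=2,3,4,\ldots$ in turn, by elementary matrix operations. The only obstruction at stage $n$ is an integer, a trace, and we cancel it by adding a single periodic orbit of large index. As $n$ grows, all branches take a long time, and this allows us to store the horseshoe at a very small scale near a flat homoclinic orbit. The resulting path of maps converges in $C^r$, and its invariant sets converge to a set with no periodic points. We then appeal to a general principle.

\begin{thm}[Theorem \ref{thm:ray} and Proposition \ref{prop:close}]\label{thm:intro_ray}
Suppose an isolated invariant set is continued along a $C^r$-convergent path of maps, and that isolated periodic orbits are added along the way. Then there is a single $C^r$ self-map of a closed manifold whose recurrent points are the added orbits, the recurrent points of the limit set, and one sink.
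\end{thm}

Several ingredients are borrowed. Continuation is due to Conley \cite{conley}. The use of small perturbations of a flat homoclinic orbit to produce complicated $C^r$ dynamics goes back to Misiurewicz \cite{mis}, see also \cite{buzzi}. Polynomial matrices and their elementary operations are standard in symbolic dynamics \cite{bw}. Replacing periodic points by an irrational rotation is a device from Wilson's plug \cite{wilson}. No stable homotopy theory is needed, only Dold's index.

\textbf{Outline.}
Section \ref{sec:cont} proves Theorem \ref{thm:intro_ray}. Section \ref{sec:machine} defines a family of maps that can run a given dynamical system at small scale, with prescribed delays, and shows how to merge two delays into one. Section \ref{sec:matrices} realizes polynomial matrices and their elementary operations in this family, with exponential bounds. Section \ref{sec:proof} assembles the path and proves Theorem \ref{thm:main}.

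\section{Continuations}\label{sec:cont}

In this section we turn an infinite path of isolated invariant sets into one map. The integer $r\geq1$ is fixed throughout the paper.

\subsection{Basic definitions and lemmas}

Let $g$ be a continuous map from an open subset of $Y=\R^D$ to $Y$. A \textbf{full orbit} is a sequence $(y_t)_{t\in\Z}$ with $y_{t+1}=g(y_t)$. We write $\Inv(N)$ for the union of the full orbits contained in $N$. A compact set $S$ is \textbf{isolated} if $S=\Inv(N)$ for some neighborhood $N$ of $S$. The same then holds for every smaller neighborhood. Given a continuous family of maps $g_s$, with $s$ in a compact interval $J$, a \textbf{continuation} is a compact subset of $Y\times J$ that is isolated for the map $(y,s)\mapsto(g_s(y),s)$.

A point is \textbf{recurrent} if it lies in its own $\omega$-limit set. If its orbit is bounded, this limit set is a union of full orbits. A continuous function that is eventually monotone along the orbit is constant on the limit set.

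We use the Lefschetz--Hopf formula and the homotopy, product and commutativity properties of the fixed-point index \cite{dold}. They have the following consequence for a map of the form $(y,x)\mapsto(g_x(y),h(x))$. If $x_0$ is a hyperbolic attracting fixed point of $h$, then the index of each iterate at $(y,x_0)$ equals the index of the same iterate of $g_{x_0}$ at $y$. To see this, deform $g_x$ to $g_{x_0}$.

\begin{lem}\label{lem:slow}
Let $g_s$ be a continuous family for $0<s\leq1$. Let $\mc U\subset Y\times(0,1]$ be closed and bounded, with slices $\mc U_s$, and let $\mc V$ be an open set containing $\Inv(\mc U_s,g_s)\times\{s\}$ for every $s$. There is a continuous function $e>0$ on $(0,1]$ such that every sequence $(y_t,s_t)_{t\in\Z}$ in $\mc U$ with
\[ y_{t+1}=g_{s_t}(y_t),\qquad |s_{t+1}-s_t|\leq e(s_t) \]
lies in $\mc V$.
\end{lem}

\begin{proof}
By compactness, for each $j$ there are $N_j$ and $e_j>0$ such that $(y_0,s_0)\in\mc V$ whenever $s_0\in[2^{-j-1},2^{-j}]$ and $|s_t-s_0|\leq e_j$ for $|t|\leq N_j$. Choose $e(s)\leq s/10$ so that $e\leq\min(e_j,2^{-j-3})/N_j$ on $[2^{-j-2},2^{-j+1}]$ for every $j$.
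\end{proof}

We will also use that for any positive continuous function on $(0,1]$, there is a positive smooth function that is bounded by it together with its first $r$ derivatives. This follows by a partition of unity.

\subsection{Rays}

\begin{df}\label{df:ray}
A \textbf{ray} consists of
\begin{itemize}
\item a $C^r$ map $Y\times\R\to Y$, written $g_s(y)$, with $g_s=g_0$ for $s\leq0$,
\item a subdivision of $(0,1]$ into closed intervals that accumulate only at $0$, and
\item a continuation over each interval, such that the union $\mc S$ of these is bounded.
\end{itemize}
Some of the intervals, denoted $J_n$ and not containing $1$, are distinguished. The continuation over $J_n$ is the disjoint union of a continuation and a set $O_n\times J_n$, where $O_n$ is a periodic orbit of $g_s$ for all $s\in J_n$. The continuations over adjacent intervals must agree at the common endpoint, except that $O_n$ is left out at the upper endpoint of $J_n$.

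We call $O_n$ the \textbf{added orbits}. The \textbf{limit set} is $K=\{y:(y,0)\in\overline{\mc S}\}$.
\end{df}

So as $s$ decreases, the orbit $O_n$ appears at the top of $J_n$ and is continued from then on.

\begin{thm}\label{thm:ray}
For every ray there is a $C^r$ map $F$, defined on an open subset of $Y\times\R^2$, with an isolated set whose recurrent points are the following:
\begin{itemize}
\item one copy of each added orbit $O_n$, with the same period and the same indices for all iterates;
\item the points $(y,0,0)$ with $y\in K$ recurrent for $g_0$, on which $F$ acts by $g_0$.
\end{itemize}
\end{thm}

\begin{proof}
We add the parameter $s$ and a second slow variable $c$ as coordinates. The variable $c$ ejects every orbit that strays from $\mc S$, and $s$ drifts monotonically along the remaining orbits, except at one point of each $J_n$.

\emph{Auxiliary functions.}
Choose a smooth function $\beta_n\colon\R\to[0,3]$ supported in the interior of $J_n$, and points $s_n<s_n'$, such that $\beta_n(s_n')=3$, the point $s_n$ is the only one below $s_n'$ at which $\beta_n=1$, and $\beta_n'(s_n)>0$. Let $\beta\colon Y\times(0,1]\to[0,3]$ be a smooth function that vanishes for $s\notin\bigcup J_n$, equals $\beta_n(s)$ near $O_n\times J_n$, and vanishes near the rest of $\mc S$. Then $\beta(g_s(y),s)=\beta(y,s)$ near $\mc S$.

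Let $\mc S^\circ$ be obtained from $\mc S$ by deleting the points of $O_n\times J_n$ with $s>s_n'$. Choose a closed bounded neighborhood $\mc U$ of $\mc S^\circ$ in $Y\times(0,1]$, so small that
\begin{itemize}
\item $\Inv(\mc U_s,g_s)\times\{s\}\subset\mc S$ for all $s$,
\item $\beta>2$ on $(\mc S\cap\mc U)\setminus\mc S^\circ$, and
\item the closure of $\mc U$ meets $\{s=0\}$ in $K\times\{0\}$.
\end{itemize}
On $\mc S\cap\mc U$ we then have $\beta=1$ only at the sets $O_n\times\{s_n\}$. Let $\kappa\geq0$ be a smooth function on $Y\times\R$ whose zero set is the closure of a closed neighborhood of $\mc S^\circ$ lying in the interior of $\mc U$. There is an open neighborhood $\mc V$ of $\mc S\cap\mc U$ on which
\begin{equation}\label{eq:V}
\beta(g_s(y),s)=\beta(y,s),\qquad\text{and}\qquad \kappa=0\ \text{ or }\ \beta>2.
\end{equation}
Fix a closed ball $Y_0$ whose interior contains the closure of the projection of $\mc U$. Choose a smooth function $0<\delta(s)\leq1/10$ on $(0,1]$, tending to zero with $r$ derivatives as $s\to0$, such that $\kappa>5\delta(s)$ on $(Y_0\times(0,1])\setminus\mc U$. Extend all of these functions a little past $s=1$.

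\emph{The map.}
For $s>0$ write $u=c/\delta(s)$, and define $F(y,s,c)=(y',s',\delta(s')u')$ by
\begin{equation}\label{eq:F}
y'=g_s(y),\qquad s'=s-\eta(s)(u+\beta),\qquad u'=u+\delta(s)(u^2-1)+\kappa/\delta(s).
\end{equation}
Here $\eta>0$ is a smooth function still to be chosen. Equivalently,
\[ c'=\frac{\delta(s')}{\delta(s)}\,\bigl(c+c^2-\delta(s)^2+\kappa\bigr). \]
For $s\leq0$ put $F(y,s,c)=(g_0(y),s,c+c^2+\kappa)$. Let $B=Y_0\times[-1,1]\times[-\frac14,\frac14]$. We take $\eta$ so small, with its derivatives, that the following hold near $B$.
\begin{enumerate}
\item The functions $s'-s$ and $\delta(s')/\delta(s)-1$ tend to zero with $r$ derivatives as $s\to0$. Hence $F$ is $C^r$.
\item $|s'-s|\leq e(s)\leq s/10$, where $e$ is given by Lemma \ref{lem:slow} for $\mc U$ and $\mc V$.
\item $|\delta(s')/\delta(s)-1|\leq|c|/8$ whenever $|u|\geq2$.
\item $\eta(s)\,|\partial_s\beta|\leq1/2$ at all parameters within $s/10$ of $s$.
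\end{enumerate}

\emph{Isolation.}
Consider a full orbit in $B$. Either $s\leq0$ is constant along it, or $s>0$ throughout. In the first case $c$ is nondecreasing and its increments $c^2+\kappa$ tend to zero at both ends. So $c=\kappa=0$ throughout, and the orbit lies in $K\times\{(0,0)\}$.

Suppose $s>0$. The function $u+\delta(u^2-1)$ is increasing in $u$ on $B$, and by (3) we have $c'\geq c+c^2/2$ whenever $|u|\geq2$. If $u\geq2$ at some time, then this persists, and the orbit leaves $B$ in forward time. If $u\leq-2$ at some time, then this holds at all earlier times, and the orbit leaves $B$ in backward time. Therefore $|u|<2$ throughout. By \eqref{eq:F} this gives $\kappa<5\delta$, so $(y,s)$ stays in $\mc U$. By Lemma \ref{lem:slow} it stays in $\mc V$.

The orbit cannot reach $s=1$. Near that level $\beta=0$, and hence $\kappa=0$ by \eqref{eq:V}. If $s_t=1$, then $s_{t-1}\leq s_t$ forces $u_{t-1}\leq0$. It follows that $u_t<0$ and $s_{t+1}>1$, a contradiction. We conclude that $\Inv(B)$ lies in the interior of $B$.

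\emph{Recurrence.}
Take a recurrent point of $\Inv(B)$ with $s>0$. If $u_0<-1$, then $u_t\geq\min(u_1,-1)>u_0$ for all $t\geq1$, which is impossible. So $u\geq-1$ along the forward orbit.

Put $\psi=u+\beta$, and suppose $\psi\leq0$ at some time. Then $-1\leq u\leq0$ and $\beta\leq1$, so $\kappa=0$ and $u'\leq u$. By \eqref{eq:V} and (4), the value of $\beta$ increases by at most $|\psi|/2$. So $\psi\leq0$ at the next time as well. Since $s'-s=-\eta\psi$, the coordinate $s$ is eventually monotone, and it is therefore constant on the $\omega$-limit set.

On that set $\psi=0$ and $(y,s)\in\mc S\cap\mc U$. Thus $u=-\beta$ is constant along the orbit of our point. As $\beta\leq1$ we have $\kappa=0$, and \eqref{eq:F} gives $u^2=1$. Hence $u=-1$ and $\beta=1$, so that $s=s_n$ and $y\in O_n$ for some $n$.

Near these points, $(s,u)$ evolves independently of $y$. It has a fixed point at $(s_n,-1)$ with eigenvalues $1-\eta\beta_n'$ and $1-2\delta$, both in $(0,1)$. So these points form a periodic orbit with the same indices as $O_n$.
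\end{proof}

\subsection{Passing to a closed manifold}

\begin{prop}\label{prop:close}
Let $S$ be an isolated set of a $C^r$ map $F$ defined on an open subset of $\R^D$. There are a closed connected smooth manifold $M$ of dimension $D+2$ and a $C^r$ map $f\colon M\to M$, whose recurrent points are one fixed point near which $f$ is constant, and a copy of the recurrent points of $F|_S$. On this copy $f$ agrees with $F$, and the indices of isolated periodic points are those of $F$ multiplied by $-1$.
\end{prop}

\begin{proof}
We use the existence of polyhedral filtration pairs \cite[\S3]{fr}. It provides a compact pair $(N,L)$ in $\R^D$, homeomorphic to a finite simplicial pair, such that $S$ lies in the interior of $N\setminus L$ and is the union of the full orbits in $N\setminus L$. Moreover $F$ induces a continuous based self-map of $N/L$ that is constant near the basepoint.

Let $h$ be a based self-map of $S^1=\R\cup\{\infty\}$ with $h(x)=2x$ near $0$, with $|h(x)|\geq2|x|$ everywhere, and with $h=\infty$ near $\infty$. Then $X=(N/L)\wedge S^1$ is a connected finite polyhedron with a self-map $F\wedge h$. This map is constant near the basepoint $*$, and its full orbits that avoid $*$ are those in $S\times\{0\}$. The factor $h$ multiplies indices by $-1$.

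Write $X$ as a quotient of a compact subset of $\R^{D+1}$ by a closed subset. Choose a continuous function $\xi$ with values in $[0,1]$ that vanishes exactly on that closed subset and equals $1$ near $S\times\{0\}$. Then $z\mapsto\xi(z)(z,1)$ embeds $X$ in $\R^{D+2}$, and the image is flat near $S$. Take a connected compact smooth neighborhood of $X$ that retracts to $X$, by a retraction that is the orthogonal projection near $S$. Let $M$ be its double. Composing the retraction $M\to X$ with $F\wedge h$ gives a continuous map $f_0\colon M\to M$. It is $C^r$ near $S$ and constant near $*$, and by commutativity it has the same indices as $F\wedge h$.

Choose small open neighborhoods $\Omega$ of $*$ and $\Omega'$ of $S$, and approximate $f_0$ uniformly by a $C^r$ map $f$ that agrees with it on $\Omega\cup\Omega'$. Every full $f_0$-orbit avoiding $\Omega$ lies in $S$. By compactness, if the approximation is close enough, every full $f$-orbit avoiding $\Omega$ lies in $\Omega'$. It is then an $f_0$-orbit, and so lies in $S$. A recurrent point whose $\omega$-limit set meets $\Omega$ is eventually mapped to $*$, and therefore equals $*$.
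\end{proof}

\section{Dynamics with delays}\label{sec:machine}

In this section we define a family of maps that we call the machine. It stores a point of $\R^3$ at a small scale, expands it linearly until it becomes visible, reads it, and then stores a new point. The longer the delay between readings, the smaller is the $C^r$ norm of the term that does the storing.

\subsection{The machine}

Let $Z=\R^3$ be the space of \textbf{data}, and let $V=\R\times Z$. We write $v\in V$ as $(v_0,\underline v)$, and put $\pi(v)=\underline v/v_0$ when $v_0>0$. Fix a number $\lambda\geq4$, to be chosen in Section \ref{sec:proof}, and a complex number $\omega$ of modulus one that is not a root of unity. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$.

A \textbf{write map} is a smooth compactly supported map $Z\to V$. A \textbf{setting} is a tuple
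\[ (\iota,\sigma,\nu;\,W,W^*,W^\circ) \]
of three real numbers and three write maps. A \textbf{state} is a point
\[ (v,v^*,\gamma,\theta)\in V\times V\times\R\times\C^2=\R^{13}. \]
We call $v$ and $v^*$ the two registers, and we abbreviate
\[ k=\chi(v_0),\qquad k^*=\chi(v_0^*),\qquad \bar k=\chi(v_0+v_0^*). \]

\begin{df}
The \textbf{machine} with a given setting is the following smooth self-map of the space of states. The last two coordinates evolve by
\[ \gamma'=kk^*\gamma+(1-k),\qquad \theta'=k\omega\theta+(1-k)e_1+k(1-k)e_2, \]
where $e_1,e_2$ is the standard basis of $\C^2$. The registers evolve by $(1-\iota)$ times the first rule
\begin{align*}
v'&=\bar k\lambda v+(1-\bar k)\,W(\pi(v+v^*)),\\
(v^*)'&=\bar k\lambda v^*+(1-\bar k)\,W^*(\pi(v+v^*)),
\end{align*}
plus $\iota$ times the second rule
\begin{align*}
v'&=k\bigl(k^*+(1-k^*)\sigma\bigr)\lambda v+k(1-k^*)\,W^\circ(\pi(v^*))+(1-k)\,W(\pi(v)),\\
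(v^*)'&=kk^*\nu\gamma\lambda v^*+(1-k)\,W^*(\pi(v)).
\end{align*}
\end{df}

Each occurrence of $\pi$ is multiplied by a factor that vanishes unless the denominator exceeds $\frac12$, so these formulas are smooth. They are affine in the write maps. The second register and the second rule are needed only in Section \ref{sec:bypass}. The coordinate $\theta$ will rule out periodic points in the limit set, and $\gamma$ will rule out entropy.

\begin{df}\label{df:quiet}
A step of the machine is \textbf{quiet} if
\[ v'=\lambda v,\qquad \theta'=\omega\theta,\qquad \gamma'\leq\gamma,\qquad (v^*)'=(1-\iota+\iota\nu\gamma')\lambda v^*. \]
A continuation over a path of settings is \textbf{$N$-quiet} if on each of its orbits any two steps that are not quiet are at least $N$ apart, and if its states satisfy
\[ |v|,|v^*|\leq10\lambda,\qquad 0\leq\gamma\leq1,\qquad \tfrac15\leq|\theta|\leq2. \]
\end{df}

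\subsection{Programs}

\begin{df}
A \textbf{program} is a write map $w$ together with a compact set $T\subset[-1,1]^3$, such that near $T$ we have
\[ w(z)=\lambda^{1-j(z)}\,(1,\phi(z)), \]
where the \textbf{delay} $j\geq1$ is a locally constant integer and $T$ is isolated for the \textbf{data map} $\phi$. A \textbf{path of programs} is defined in the same way, with a smooth family of write maps over $[0,1]$ and a continuation in $Z\times[0,1]$.
\end{df}

The \textbf{standard setting} of $w$ is $(0,0,1;w,0,0)$. A \textbf{reading} is a state with $\bar k=0$, and its data is $\pi(v+v^*)$. In the standard setting, a reading with data $z$ near $T$ is followed by the \textbf{segment} of states
\begin{equation}\label{eq:segment}
\bigl(\lambda^{i-j(z)}(1,\phi(z)),\ 0,\ 1,\ \omega^{i-1}e_1\bigr),\qquad i=1,\ldots,j(z),
\end{equation}
provided that also $k=0$ at the reading. The last of these states is a reading with $k=0$ and data $\phi(z)$. Let $\widehat T$ be the union of the segments for $z\in T$.

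\begin{lem}\label{lem:program}
The set $\widehat T$ is isolated. A path of programs with delays at least $N$ gives an $N$-quiet continuation. An isolated fixed point $z\in T$ of $\phi$ gives a periodic orbit of minimal period $j(z)$, and at each point of this orbit the index of the iterate of order $i\,j(z)$ equals the index of $\phi^i$ at $z$.
\end{lem}

\begin{proof}
The set $\widehat T$ is compact and is a union of full orbits. A full orbit that stays near $\widehat T$ has readings at bounded intervals, with $k=0$ and data near $T$. After each of them it follows \eqref{eq:segment} exactly. So its data form a full orbit of $\phi$ near $T$, and therefore lie in $T$. The same argument applies with a parameter. All steps other than readings are quiet.

Near the reading on the periodic orbit, the return map is the composite of $\pi(v+v^*)$ with the map sending $z$ to the last state of its segment. The composite in the other order is $\phi$. The claim about indices follows from commutativity.
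\end{proof}

\begin{rmk}\label{rmk:germ}
If two programs have the same set $T$ and their write maps agree near $T$, then the straight line between them is a path of programs.
\end{rmk}

\subsection{Bypassing a reading}\label{sec:bypass}

Along a path of programs the delays cannot change. We need one more operation, which replaces two consecutive delays by their sum.

Let $(w,T)$ be a program, and suppose that $T$ is the disjoint union of compact sets $T_0$ and $T_1$ with $\phi(T_1)\subset T_0$. Suppose that the delay equals $p$ on $T_1$, and that $w=w^0+w^1$, where $w^0$ vanishes near $T_1$ and $w^1$ vanishes near $T_0$. Let $w^\sharp$ be a write map such that
\[ w^\sharp=0\ \text{ near }T_0,\qquad w^\sharp=\lambda^{-p}\,w^0\circ\phi\ \text{ near }T_1. \]
Then $w^0+w^\sharp$ has data map $\phi'$ equal to $\phi$ near $T_0$ and to $\phi^2$ near $T_1$. A full orbit of $\phi'$ near $T$ expands to a full orbit of $\phi$ near $T$. Hence $T'=\Inv(T,\phi')$ is isolated, and $(w^0+w^\sharp,T')$ is a program.

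\begin{prop}\label{prop:bypass}
Suppose that all delays of $(w,T)$ are at least $N$. Over the piecewise linear path through the following settings there is an $N$-quiet continuation from $\widehat T$ to $\widehat{T'}$.
\[
\begin{array}{c|ccc|ccc}
\text{row}&\iota&\sigma&\nu&W&W^*&W^\circ\\ \hline
0&0&0&1&w^0+w^1&0&0\\
1&0&0&1&w^0&w^1&w^0\\
2&1&0&1&w^0&w^1&w^0\\
3&1&0&1&w^0+w^\sharp&w^1&w^0\\
4&1&1&1&w^0+w^\sharp&w^1&0\\
5&1&1&0&w^0+w^\sharp&0&0\\
6&0&0&1&w^0+w^\sharp&0&0
\end{array}
\]
\end{prop}

\begin{proof}
\emph{From row 0 to row 1.} Only the first rule is active, and $W+W^*=w$. So $v+v^*$ evolves exactly as $v$ does in the standard setting. After a reading with data near $T_1$, the signal is shared between the registers in the ratio $(1-\tau):\tau$, where $\tau$ is the parameter. After a reading with data near $T_0$, it lies in $v$ alone. Since $\phi(T_1)\subset T_0$, at least one of any two consecutive readings has $v^*=0$ and $k=0$, and such a reading resets $(\gamma,\theta)$ to $(1,e_1)$. So a nearby full orbit is determined by its data, and we get a continuation as in Lemma \ref{lem:program}.

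The only steps with $0<k<1$ are readings of a shared signal. Just before such a step, $\theta$ is a unit vector in $\C e_1$. Just after it, $|\theta|\geq\max(|2k-1|,k(1-k))\geq\frac15$.

\emph{From row 1 to row 2.} At row 1 each signal lies in a single register. On a nearby full orbit of any of the interpolated maps, one register is exactly zero after each reading, and it stays zero until the next one. While $v^*$ is nonzero we have $\gamma=1$, and $w^1$ vanishes near the data that $v^*$ carries. On such states the two rules agree. So the nearby full orbits are those of row 1, and the constant family is a continuation.

\emph{From row 2 to row 5.} Only the second rule is active. The image of a state with $k=0$ now depends only on $z=\pi(v)$. We claim that for $z$ near $T'$, the next state with $k\neq1$ has $v=(1,\phi'(z))$, and that it occurs after the delay prescribed by $w^0+w^\sharp$.

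If $z$ is near $T_0$, the orbit follows \eqref{eq:segment}. Suppose that $z$ is near $T_1$. Between rows 2 and 4, after $p$ steps we reach
\[ v^*=(1,\phi(z)),\qquad v=\tau\lambda^{-1}w^0(\phi(z)), \]
where $\tau$ runs from $0$ to $1$ between rows 2 and 3 and equals $1$ afterwards. At this state $k=1$ and $k^*=0$. The next state therefore has $v^*=0$ and
\[ v=\bigl(\sigma\tau+1-\sigma\bigr)\,w^0(\phi(z))=w^0(\phi(z)), \]
because $\sigma=0$ whenever $\tau\neq1$. From there $v$ is multiplied by $\lambda$ at each step, and the claim follows. Between rows 4 and 5 the register $v$ does not depend on $v^*$, and it simply grows from $w^\sharp(z)$. This proves the claim in that case too. Here $v^*$ remains a nonnegative multiple of $(1,\phi(z))$, and $v_0^*\leq\lambda$.

Take the union of these orbit segments over $z\in T'$. By the proof of Lemma \ref{lem:program} it is a continuation. At row 2 it is the set found before, since full orbits of $\phi$ in $T$ correspond to full orbits of $\phi'$ in $T'$. At row 5 it is $\widehat{T'}$.

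\emph{From row 5 to row 6.} Here $W^*=0$. So $v^*=0$ on every nearby full orbit, and on such states the machine does not depend on $(\iota,\sigma,\nu)$. The constant family $\widehat{T'}$ is a continuation.

Between rows 4 and 5, every step with $k=1$ is quiet, because $\gamma'=k^*\gamma$. In the other parts of the path, every step with $\bar k=1$ is quiet. The remaining steps are separated by delays of the original program.
\end{proof}

\section{Polynomial matrices}\label{sec:matrices}

In this section we attach programs to matrices over $\Z[t]$, and realize the algebraic operations we need by continuations. The point is to keep the $C^r$ norms under exponential control.

We fix $\rho=10^{-3}$ and assume that $\lambda\geq\rho^{-r}$. The letters $C$ and $\Theta$ denote constants that depend only on $r$. In particular they do not depend on $\lambda$.

\subsection{Graphs and their programs}

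\begin{df}\label{df:move}
Let $n\geq2$. A \textbf{move of level $n$} is a smooth path of settings over $[0,1]$, with $(\iota,\sigma,\nu)\in[0,1]^3$, together with an $(n/3)$-quiet continuation. We require that the three write maps, as functions on $Z\times[0,1]$, have $C^r$ norm at most
\[ C\,\Theta^n\lambda^{1-n/3}. \]
\end{df}

By a \textbf{graph} we mean a finite directed graph in which each edge $e$ has a sign $\epsilon_e=\pm1$ and an integer length $|e|\geq1$. Its \textbf{matrix} $M$ has entries $M_{ab}=\sum\epsilon_e t^{|e|}$, summed over the edges from $a$ to $b$. Its \textbf{weight} is $\sum_e\rho^{|e|}$. Each matrix over $t\Z[t]$ comes from a unique \textbf{reduced} graph, in which no two edges cancel. We write $\|M\|$ for the weight of this graph. This is a submultiplicative norm.

Each vertex $a$ also carries a label $\ell_a$ and a width $h_a$, such that the intervals $[\ell_a-2h_a,\ell_a+2h_a]$ are disjoint subsets of $(0,1)$. A graph is \textbf{admissible at level $n$} if its weight is at most $1/20$, its edges have length at least $n/3$, and its widths are at least $\rho^{3n}$.

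Write $Z=\R^2\times\R$, with coordinates $(x,\ell)$. A \textbf{layout} assigns to each edge $e$ a square $Q_e\subset\R^2$ with sides parallel to the axes, of half-side $\rho^{|e|}$, whose center $x_e$ lies on the first axis. For the edges leaving any one vertex, we require the concentric squares of twice the size to be disjoint and to lie in $(-1,1)^2$. Admissible graphs have layouts.

For an edge $e$ from $a$ to $b$, let
\[ \phi_e(x)=\rho^{-|e|}\diag(\epsilon_e,1)(x-x_e), \]
which maps $Q_e$ onto $[-1,1]^2$. Fix a bump function $\xi$ on $\R^3$, equal to $1$ on $[-1,1]^3$ and supported in $(-2,2)^3$. Put
\begin{equation}\label{eq:edge}
w^e(x,\ell)=\lambda^{1-|e|}\ \xi\Bigl(\frac{x-x_e}{\rho^{|e|}},\frac{\ell-\ell_a}{h_a}\Bigr)\,\bigl(1,\phi_e(x),\ell_b\bigr).
\end{equation}
The \textbf{program of the layout} has write map $w=\sum_ew^e$, and its set $T$ is the union of the full orbits in the boxes $Q_e\times[\ell_a-h_a,\ell_a+h_a]$. This set lies in the interior of the boxes. Indeed, on a full orbit the last coordinate is a label, and $\phi_e$ sends $\partial Q_e$ outside all of the squares.

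The summands $w^e$ have disjoint supports. For an admissible graph, each has $C^r$ norm at most
\begin{equation}\label{eq:bound}
C\lambda^{1-|e|}\rho^{-r(|e|+3n)}\ \leq\ C\rho^{-4rn}\lambda^{1-n/3},
\end{equation}
where we use $\lambda\rho^r\geq1$ and $|e|\geq n/3$. The same bound holds with a parameter, when the centers move linearly.

We say that two programs are \textbf{connected at level $n$} if their standard settings and isolated sets are joined by at most $C$ moves of level $n$.

\begin{lem}\label{lem:cancel}
Suppose two graphs are admissible at level $n$, and have the same labelled vertices and the same matrix. Then the programs of any layouts of them are connected at level $n$.
\end{lem}

\begin{proof}
First take two layouts of one graph. Move each center linearly from $(x,0)$ to $(x,x)$, then to $(x',x)$, and then to $(x',0)$, where $x'$ is its new position. At all times the doubled squares at a vertex have disjoint projections to one of the axes. So formula \eqref{eq:edge} gives three paths of programs, which are moves by \eqref{eq:bound}.

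It remains to cancel pairs of edges with the same source, target and length and with opposite signs. We cancel all pairs simultaneously. Choose a layout in which a pair of length $j$ has a reserved interval of radius $6\rho^j$. This is possible since the weight is at most $1/20$. In coordinates $(y_1,y_2)$ centered on this interval and rescaled by $\rho^{-j}$, put the positive edge at $(3,0)$ and the negative edge at $(-3,0)$.

Let $\Psi$ be a smooth function with $\Psi(y)=|y|-3$ for $|y|\geq1$ and $-3\leq\Psi\leq-2$ on $[-1,1]$. Replace the two squares by the rectangle $|y_1|\leq5$, $|y_2|\leq1$, and the two maps $\phi_e$ by
\[ (y_1,y_2)\longmapsto(\Psi(y_1)+5\tau,\ y_2),\qquad 0\leq\tau\leq1. \]
Define the write map as in \eqref{eq:edge}, with a cutoff supported in $|y_1|<6$, $|y_2|<2$. The boundary of the rectangle is mapped outside $(-1,1)^2$ for every $\tau$, so this is a path of programs. It satisfies \eqref{eq:bound}. At $\tau=0$ it has the same isolated set as the original program and agrees with it near that set. At $\tau=1$ the whole rectangle is mapped outside $(-1,1)^2$, so the same is true for the program with the pairs deleted. Remark \ref{rmk:germ} finishes the proof.
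\end{proof}

In view of this lemma we speak of the program of a matrix, meaning the program of any layout of its reduced graph.

\subsection{Elementary operations}

Let $E_{ab}$ denote a matrix unit. An \textbf{elementary operation of exponent $p$} replaces $M$ by the matrix $M'$ defined by
\[ 1-M'=(1+\epsilon t^pE_{ab})(1-M),\qquad a\neq b,\quad\epsilon=\pm1. \]
It preserves $\det(1-M)$.

\begin{prop}\label{prop:elementary}
Suppose that the reduced graph of $M$ is admissible at level $n$, that $\|M\|\leq10\rho$, and that $p\geq n/3$. Then the programs of $M$ and $M'$ are connected at level $n$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cancel} we may add two edges of length $p$ from $a$ to $b$, an edge $e$ of sign $\epsilon$ and an edge of sign $-\epsilon$. Now delete $e$, and for each edge $e'$ leaving $b$ insert the composite edge $ee'$, of length $p+|e'|$ and sign $\epsilon\epsilon_{e'}$. The resulting graph has matrix
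\[ M-\epsilon t^pE_{ab}+\epsilon t^pE_{ab}M=M'. \]
The squares $Q_{ee'}=\phi_e^{-1}(Q_{e'})$ give it a layout. Both graphs have weight at most $13\rho$, so they are admissible.

Apply Proposition \ref{prop:bypass} with $T_1$ the part of $T$ on the edge $e$, with $w^1=w^e$, and with $w^\sharp=\sum_{e'}w^{ee'}$. The condition $\phi(T_1)\subset T_0$ holds because $a\neq b$. The program $(w^0+w^\sharp,T')$ is that of the new layout, and the six linear paths are moves by \eqref{eq:bound}. Finally, pass to the reduced graph by Lemma \ref{lem:cancel}.
\end{proof}

\subsection{Adding one orbit of large index}

Next we enlarge a matrix by a diagonal block of size $m$, at the cost of a single periodic orbit.

\begin{prop}\label{prop:add}
Let $(w,T)$ be the program of a layout that is admissible at level $n$, and suppose that all label intervals lie in $(2^{1-n},1)$. Let $1\leq m\leq\rho^{1-n}$ and $\epsilon=\pm1$. There is a write map $\tilde w$ and a point $z_n\notin T$ with the following properties.
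\begin{itemize}
\item $(w,T)$ is connected at level $n$ to $(\tilde w,T)$.
\item $(\tilde w,T\sqcup\{z_n\})$ is a program. The point $z_n$ has delay $n$ and is fixed by the data map $\phi$. The index of $\phi^i$ at $z_n$ is $m\epsilon^i$.
\item $(\tilde w,T\sqcup\{z_n\})$ is connected at level $n$ to the program of the graph obtained by adding $m$ vertices, each with one loop of length $n$ and sign $\epsilon$. The new widths are at least $\rho^{3n}$, and the new label intervals lie in $(2^{-n},2^{1-n})$.
\end{itemize}
\end{prop}

\begin{proof}
We only change the write map in the slab $2^{-n}<\ell<2^{1-n}$, on which $w=0$. So $T$ is carried along unchanged. On the slab use the coordinates $x_2$ and
\[ \zeta=2^{n+2}\bigl(x_1+\sqrt{-1}\,(\ell-3\cdot2^{-n-1})\bigr). \]

Choose $\zeta_0$ with $|\zeta_0|=\frac12$ such that the roots of $\zeta^m=\zeta_0^m$ have imaginary parts differing by at least $m^{-2}$, and such that the critical values of
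\[ P_\tau(\zeta)=\frac{\zeta^{m+1}}{m+1}-\tau\zeta_0^m\zeta \]
have distinct imaginary parts for $\tau=1$. A generic argument close to $\frac\pi2+\frac\pi{2m}$ will do. By scaling, the second property then holds for all $\tau>0$.

Let $\Phi_\tau$ be the time $1/(10m)$ map of the flow $\dot\zeta=\overline{P_\tau'(\zeta)}$ on the unit disc. These trajectories stay in $|\zeta|\leq1+1/m$, so the derivatives of $\Phi_\tau(\zeta)$ in $(\zeta,\tau)$ up to order $r$ are at most $Cm^r$. The flow is the gradient flow of $\operatorname{Re}P_\tau$, and it preserves $\operatorname{Im}P_\tau$. A bounded trajectory converges to critical points at both ends. These have the same value of $\operatorname{Im}P_\tau$, so they coincide, and the trajectory is constant. Hence the only full orbits of $\Phi_\tau$ in the unit disc are the roots of $\zeta^m=\tau\zeta_0^m$.

Consider the data maps
\[ \phi_\tau(\zeta,x_2)=(\Phi_\tau(\zeta),\,2\epsilon x_2) \]
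with delay $n$. Cut off the corresponding write maps so that they are unchanged on $|\zeta|\leq\frac34$, $|x_2|\leq\frac12$ and supported in $|\zeta|<1$, $|x_2|<1$, and add them to $w$. Let $\tilde w$ be the result for $\tau=0$, and let $z_n$ be the point $\zeta=x_2=0$. The first claim is Remark \ref{rmk:germ}.

As $\tau$ runs from $0$ to $1$ we get a path of programs, along which $z_n$ splits into $m$ hyperbolic fixed points $z^1,\ldots,z^m$. At each of them the derivative $B^j$ is a symmetric matrix with eigenvalues $2\epsilon$, $\mu$ and $\mu^{-1}$, where $1<\mu<2$. The index of the $i$th iterate at $z^j$ is the sign of
\[ (1-(2\epsilon)^i)(1-\mu^i)(1-\mu^{-i}), \]
which is $\epsilon^i$. By homotopy invariance the index at $z_n$ is $m\epsilon^i$.

Take the last coordinates of the points $z^j$ as the new labels, with width $h=2^{-n-2}/(5m^2)\geq\rho^{3n}$. Interpolate linearly from the write map in the slab to
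\[ \sum_j\lambda^{1-n}\,\xi\bigl((z-z^j)/h\bigr)\,\bigl(1,\ z^j+B^j(z-z^j)\bigr). \]
The fixed points and their derivatives do not change, so they remain hyperbolic, and this is a path of programs. In this formula, move each $z^j$ linearly to $x=0$, keeping its last coordinate. Conjugate $B^j$ to $\diag(2\epsilon,\mu,\mu^{-1})$ along a geodesic in $SO(3)$, and then move it linearly to $\diag(\epsilon\rho^{-n},\rho^{-n},0)$. The fixed points stay hyperbolic throughout. Near them, the final write map agrees with \eqref{eq:edge} for a loop whose square is centered at $0$, and we conclude by Remark \ref{rmk:germ}.

In all of these paths the write map in the slab is $\lambda^{1-n}$ times a map whose $C^r$ norm is polynomial in $m$, $2^n$ and $\rho^{-n}$. So they are moves of level $n$.
\end{proof}

\subsection{Removing the lowest terms}

The last ingredient is purely algebraic.

\begin{lem}\label{lem:algebra}
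Let $n\geq2$, and let $M$ be a square matrix over $t^n\Z[t]$ with $\|M\|\leq\rho$. Let $A$ be the coefficient of $t^n$, and write $\tr A=-\epsilon m$ with $m\geq0$ and $\epsilon=\pm1$. Then $m\leq\rho^{1-n}$. Moreover, at most $8\rho^{1-n}$ elementary operations, of exponents at least $n/3$, lead from $M\oplus\epsilon t^nI_m$ to a matrix $M^+$ over $t^{n+1}\Z[t]$ with $\|M^+\|\leq\rho$. All intermediate matrices have norm at most $10\rho$ and involve only powers $t^j$ with $j\geq n/3$.
\end{lem}

\begin{proof}
Put $\alpha=\|t^nA\|\leq\|M\|\leq\rho$, so that $m\rho^n\leq\alpha$. Let $\tilde M=M\oplus\epsilon t^nI_m$, and let $\tilde A$ be its coefficient of $t^n$. Then $\tr\tilde A=0$ and $\|t^n\tilde A\|\leq2\alpha$. Write $\tilde A=\sum_iA_i$ without cancellation, where each $A_i$ is $\pm E_{ab}$ or $E_{aa}-E_{bb}$ with $a\neq b$. There are at most $2\alpha\rho^{-n}$ terms.

If $A_i=\pm E_{ab}$, let $1+D_i=1+t^nA_i$. Otherwise put $x=t^{\lfloor n/2\rfloor}$ and $y=t^{\lceil n/2\rceil}$, and let $1+D_i$ be the following product in the rows and columns $a,b$:
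\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}
\begin{pmatrix}1&-x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-y&1\end{pmatrix}
=\begin{pmatrix}1+xy+x^2y^2&-x^2y\\xy^2&1-xy\end{pmatrix}.
\]
Note that $\lfloor n/2\rfloor\geq n/3$. In both cases $D_i=t^nA_i+D_i'$, where $D_i'$ is divisible by $t^{n+1}$ and $\|D_i'\|\leq3\rho^{n+1}$. Hence
\[ \sum_i\|D_i'\|\leq6\rho\alpha,\qquad d:=\sum_i\|D_i\|\leq3\alpha. \]

Define $M^+$ by $1-M^+=\prod_i(1+D_i)\cdot(1-\tilde M)$. Expanding the product gives
\[ M^+=(\tilde M-t^n\tilde A)-\sum_iD_i'+R, \]
where $R$ collects the terms with at least two factors. Each summand is divisible by $t^{n+1}$. Furthermore
\[ \|R\|\leq(e^d-1-d)+(e^d-1)\|\tilde M\|\leq d^2+4d\rho\leq21\rho\alpha. \]
Therefore $\|M^+\|\leq\|M\|-\alpha+27\rho\alpha\leq\rho$. An intermediate matrix involves some of the factors $1+D_i$ and at most four further elementary factors. So its norm is at most $(1+2\rho)e^{3\rho}(1+\rho)^4-1\leq10\rho$.
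\end{proof}

\section{The counterexample}\label{sec:proof}

We now string the moves together into a ray, identify its limit set, and compute the Lefschetz numbers.

\subsection{The ray}

Start with the $1\times1$ matrix
\[ M_2=3t^2+2t^3,\qquad 1-M_2=(1-2t)(1+t)^2, \]
whose vertex has label $3/4$ and width $1/10$. It satisfies $\|M_2\|\leq\rho$. Applying Lemma \ref{lem:algebra} repeatedly, we obtain integers $m_n\geq0$, signs $\epsilon_n$, and matrices $M_n$ over $t^n\Z[t]$ with
\[ \det(1-M_{n+1})=(1-\epsilon_nt^n)^{m_n}\det(1-M_n). \]
Since $\det(1-M_n)\equiv1$ modulo $t^n$, we have the identity of power series
\begin{equation}\label{eq:product}
\prod_{n\geq2}(1-\epsilon_nt^n)^{m_n}=\frac1{(1-2t)(1+t)^2}.
\end{equation}

At level $n$ we pass from the program of $M_n$ to that of $M_{n+1}$ as follows. If $m_n>0$, we perform the first moves of Proposition \ref{prop:add}, then a constant move with the program $(\tilde w,T\sqcup\{z_n\})$, and then the remaining moves of that proposition. This constant move will be the distinguished interval $J_n$. If $m_n=0$, we just perform a constant move. We then carry out the elementary operations of Lemma \ref{lem:algebra} by Proposition \ref{prop:elementary}. Altogether there are at most $C\rho^{-n}$ moves of level $n$.

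Give each move of level $n$ an interval of length $c_0\rho^{2n}$. The total length is finite, and we choose $c_0$ so that it is $1$. Arrange these intervals in order from $s=1$ down to $s=0$. Reparametrize each move by one fixed smooth function that is constant near the endpoints. We obtain smooth families
\[ q(s)=(\iota,\sigma,\nu)\in[0,1]^3,\qquad \mathbf W_s=(W,W^*,W^\circ),\qquad 0<s\leq1. \]
On the intervals of level $n$, the $C^r$ norm of $\mathbf W_s(z)$ as a function of $(z,s)$ is at most
\[ C\,\Theta^n\rho^{-2rn}\lambda^{1-n/3}. \]
Now choose $\lambda\geq\rho^{-r}$ with $\lambda^{1/3}>\Theta\rho^{-2r}$. Then this bound tends to zero. So $\mathbf W_s$ extends to a $C^r$ family with $\mathbf W_s=0$ for $s\leq0$.

The path $q(s)$ does not converge, so we make $q$ into a coordinate. Choose a smooth function $0<\eta_1(s)<1$ such that $\eta_1(s)$ and $\eta_1(s)q(s)$ tend to zero with $r$ derivatives as $s\to0$, and extend both by zero. On $Y=\R^{13}\times\R^3$ define
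\[ g_s(p,q)=\bigl(\mc M_{q,\mathbf W_s}(p),\ q+\eta_1(s)(q(s)-q)\bigr), \]
where $\mc M_{q,\mathbf W}$ is the machine with setting $(q;\mathbf W)$. Extend the family smoothly past $s=1$. It is $C^r$ on $Y\times\R$.

For $s>0$, a bounded full orbit of $g_s$ has $q=q(s)$. So the continuations of our moves give continuations for $g_s$, and their union is bounded by Definition \ref{df:quiet}. We have constructed a ray.

It has one added orbit $O_n$ for each $n\geq2$ with $m_n>0$. By Lemma \ref{lem:program} and Proposition \ref{prop:add}, this orbit has minimal period $n$. For $n\mid k$, the index of the $k$th iterate at each of its points is
\begin{equation}\label{eq:index}
m_n\epsilon_n^{k/n}.
\end{equation}

\subsection{The limit set}

\begin{lem}\label{lem:limit}
At every recurrent point of $g_0$ in the limit set $K$, we have $\theta\neq0$, and $g_0$ multiplies $\theta$ by $\omega$ and fixes the other coordinates.
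\end{lem}

\begin{proof}
The forward orbit of a point of $K$ is a limit of forward orbits in $N$-quiet continuations with $N\to\infty$. Being quiet is a closed condition, so this orbit has at most one step that is not quiet. If the point is recurrent and had one such step, it would have infinitely many. So all steps are quiet. Also $|\theta|\geq\frac15$, and $q$ is constant because $\eta_1(0)=0$.

Along the orbit $\gamma$ is nonincreasing, so by recurrence it is constant. Each register is then multiplied at every step by a fixed nonnegative number, so by recurrence it is constant too.
\end{proof}

\subsection{Periodic points, entropy and Lefschetz numbers}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:ray} to the ray just constructed, and then Proposition \ref{prop:close}. Since $Y=\R^{16}$, we obtain a $C^r$ self-map $f$ of a closed connected $20$-manifold. Its recurrent points are a sink, the orbits $O_n$, and the recurrent points of $K$.

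By Lemma \ref{lem:limit} none of the last kind is periodic, since $\omega$ is not a root of unity. So $f$ has one fixed point and at most one orbit of each minimal period $n\geq2$. Thus $\#\Fix(f^k)\leq\sum_{n\mid k}n\leq k^2$.

By Poincar\'e recurrence, an ergodic invariant probability measure is carried by the recurrent points. It is therefore either a periodic measure, or a measure on $K$ for which $f$ agrees almost everywhere with an isometry of $Y$. In both cases its entropy is zero. The variational principle gives $h(f)=0$.

The sink has index $1$. By \eqref{eq:index}, Proposition \ref{prop:close} and the Lefschetz--Hopf formula,
\[ L(f^k)=1-\sum_{n\mid k,\ n\geq2}n\,m_n\epsilon_n^{k/n}. \]
Taking the coefficient of $t^k/k$ in the logarithm of \eqref{eq:product} gives
\[ -\sum_{n\mid k,\ n\geq2}n\,m_n\epsilon_n^{k/n}=2^k+2(-1)^k. \]
Hence $L(f^k)=1+2^k+2(-1)^k$. As $L(f^k)$ is an alternating sum of $k$th powers of the eigenvalues of $f_*$, one of these eigenvalues is $2$.
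\end{proof}

\begin{rmk}
The finiteness of $r$ is used only in the choice of $\lambda$. A branch of delay $n$ has exponentially large derivatives, and the factor $\lambda^{-n}$ can absorb only finitely many of them. For the entropy statement this restriction is unavoidable, by \cite{yomdin}. Whether \eqref{eq:growth} holds for all $C^\infty$ maps is not decided by our argument.
\end{rmk}

\end{document}
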